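\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=1.15in]{geometry}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hone}{\mathbb H}
\newcommand{\Half}{\mathcal H}
\newcommand{\FM}{\mathbb M}
\newcommand{\OO}{\mathcal O}
\newcommand{\Cone}{\mathcal A}
\newcommand{\DD}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\FJ}{\operatorname{FJ}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\Pet}{\mathrm{Pet}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Finite Series]{Finite series of Jacobi forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

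\begin{abstract}
For every even positive definite lattice, a series of Jacobi forms of
weight~$k$ that satisfies the involution condition up to an index linear
in~$k$ is the beginning of an orthogonal modular form. In particular, formal
series with the involution condition converge in every rank. For paramodular
level~$N$ the length $O(kN)$ suffices, and for prime level the length
$O(k\sqrt N)$ suffices. All three orders of magnitude are best possible.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

Let $L$ be an even positive definite lattice of rank $r\ge1$ with quadratic
form~$Q$. The discriminant kernel
$\Gamma=\widetilde{\mathrm O}^+(2U\oplus L(-1))$ acts on the tube domain
$$
\Half=\{(\tau,z,\omega)\in\Hone\times L_\C\times\Hone:\ \IM\tau\IM\omega>Q(\IM z)\}.
$$
Its modular forms include the Gritsenko lifts and many Borcherds products. For
the lattice $L_N=(\Z,Nx^2)$, the group $\Gamma$ is the paramodular group
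$K(N)$ extended by the Fricke involution.

Write $M_k(L,\epsilon)$ for the modular forms of weight~$k$ with trivial
character if $\epsilon=1$, and with character $\det$ if $\epsilon=-1$. Such a
form has a Fourier-Jacobi expansion $\sum_{m\ge0}\phi_m(\tau,z)e(m\omega)$
with Jacobi forms $\phi_m\in J_{k,m}(L)$. The reflection that exchanges $\tau$
and $\omega$ imposes the \emph{involution condition}
\begin{equation}\label{eqinv}
c(n,\ell;\phi_m)=\epsilon\,c(m,\ell;\phi_n)
\end{equation}
on their Fourier coefficients. For $0\le d\le\infty$ let
$$
\FM(k,L,\epsilon)[d]=\Big\{(\phi_m)\in\prod_{m=0}^dJ_{k,m}(L):\
\text{\eqref{eqinv} holds for all $n,m\le d$ and all $\ell$}\Big\},
$$
and let $\FJ_d:M_k(L,\epsilon)\to\FM(k,L,\epsilon)[d]$ be the truncated
expansion. For $L=L_N$ we write $N$ in place of $L$; the Fricke sign of a form
in $M_k(N,\epsilon)$ is $(-1)^k\epsilon$.

Aoki, Ibukiyama and Poor~\cite{AIP} proved that $\FJ_\infty$ is an isomorphism
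when $L$ has rank one. We remove the restriction on the rank, and we replace
the infinite series by a short finite one.

\begin{theorem}[Main Theorem]\label{thmain}
For every even positive definite lattice $L$ there is a constant $C_L$ such
that $\FJ_d:M_k(L,\epsilon)\to\FM(k,L,\epsilon)[d]$ is an isomorphism for all
$k\ge1$, $\epsilon\in\{\pm1\}$ and $C_Lk\le d\le\infty$.
\end{theorem}

In weight zero only constants occur. The case $d=\infty$ is the modularity
conjecture stated by Li and Wang~\cite[\S5]{LW}, who proved that the formal
series are algebraic over the ring of modular forms. Before~\cite{AIP} it was
known for $N=1$ by Aoki~\cite{Ao00}, for $N\le4$ by Ibukiyama, Poor and
Yuen~\cite{IPY}, and for a few lattices of higher rank by Wang~\cite{Wa}.

There are convergence theorems for many other groups, due to
Bruinier~\cite{Br}, Raum~\cite{Ra15,Ra26}, Bruinier and Raum~\cite{BR15,BR24},
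Fan~\cite{Fan} and Pollack~\cite{Po}. Pollack's theorem includes orthogonal
groups, but it assumes the Levi symmetries and series at all cusps; see
\cite[Remark~1.5]{Po}. Theorem~\ref{thmain} assumes one symmetry at one cusp.
Moreover, these theorems concern infinite series and do not bound~$d$.

The finite spaces are the ones computed by Jacobi restriction~\cite{IPY,BPY}.
By \cite[Corollary~1.2]{AIP}, the dimension of $\FM(k,N,\epsilon)[d]$ is an
upper bound for that of $M_k(N,\epsilon)$ when $d>kN/6$, and the two agree
from some unspecified~$d$ on. Our second theorem bounds this~$d$ uniformly in
the weight and the level.

\begin{theorem}\label{thpara}
There is an absolute constant $C$ such that, for all $k,N\ge1$ and both signs,
$\FJ_d:M_k(N,\epsilon)\to\FM(k,N,\epsilon)[d]$ is an isomorphism for
$d\ge CkN$. If $N$ is prime, it is an isomorphism for $d\ge Ck\sqrt N$.
\end{theorem}

The powers of a cusp form show that the length in Theorem~\ref{thmain} cannot
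be $o(k)$. The two lengths in Theorem~\ref{thpara} are also of the right order.

\begin{theorem}\label{thsharp}
There is an absolute constant $c>0$ such that the following hold for all
sufficiently large~$N$.
\begin{enumerate}
\item For infinitely many $k$, the map $\FJ_d$ on $M_k(N,-1)$ is not injective
for $d\le ck\sqrt N$.
\item If $N\equiv2\bmod4$ then, for infinitely many $k$, the map $\FJ_d$ on
$M_k(N,1)$ is not surjective for $d=\lfloor ckN\rfloor$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thmain} rests on sections~\ref{secgrowth} and~\ref{secalmost}: a
long finite series is almost modular, and an almost modular function is close
to a modular form. Theorem~\ref{thpara} needs a different argument. A
dimension count shows that the series comes from a meromorphic form
(sections~\ref{secdim} and~\ref{secmero}), and a maximum principle on the polar
divisor removes the poles (sections~\ref{secred} and~\ref{sechol}).

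Several ideas are borrowed. Bounding coefficients inductively by a
quantitative Sturm bound is Pollack's strategy~\cite{Po}, although our bound
and its proof are different. The counting of zeros at torsion points is due to
Aoki~\cite{Ao22} and was refined in~\cite{LW}; it uses the order function
of~\cite{GSZ}. Dimensions of formal and of convergent series are compared
in~\cite{Br,BR15,AIP}.

\section{Notation.}

Set $e(z)=e^{2\pi iz}$. For $Z=(\tau,z,\omega)$ we always write
$$
z=x\tau+y\quad(x,y\in L_\R),\qquad v=\IM\tau,\qquad t=\IM\omega-Q(x)v,
$$
so that $\Half=\{v>0,\ t>0\}$. We call $t$ the \emph{height}. A \emph{leaf} is
a set on which $(x,y)$ is constant. It is a copy of $\Hone\times\Hone$, with
coordinates $\tau$ and $\omega-Q(x)\tau$ whose imaginary parts are $v$ and~$t$.

The Jacobi group $\Gamma^J\subset\Gamma$ is generated by $\SL(2,\Z)$ and the
integral Heisenberg group, and it preserves~$t$. The Heisenberg group
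translates $(x,y)$ by $L^2$. A matrix with bottom row $(\alpha,\beta)$ replaces
$v$ by $v/|\alpha\tau+\beta|^2$ and $x$ by $\beta x-\alpha y$. The reflection
$\sigma(\tau,z,\omega)=(\omega,z,\tau)$ has factor of automorphy~$1$ and
preserves~$vt$. We use Gritsenko's theorem that
$\Gamma=\langle\Gamma^J,\sigma\rangle$; see \cite{Gr} and \cite[\S3]{CG}. For
$F$ of weight~$k$, the function $|F|_\Pet=|F|(vt)^{k/2}$ is
$\Gamma$-invariant.

The group $\Gamma$ also acts on the cone $\Cone=\C^\times\times\Half$, and $F$
corresponds to the homogeneous function $\zeta^{-k}F(Z)$ on~$\Cone$. By the
Koecher principle no condition at the cusps is needed. The Baily-Borel
compactification~\cite{BB} of $\Gamma\backslash\Half$ has dimension $r+2$, and
its boundary has dimension one.

The space $J_{k,m}(L)$ consists of the holomorphic functions
$$
\phi(\tau,z)=\sum_{n\ge0,\ \ell\in L^*,\ Q(\ell)\le nm}c(n,\ell;\phi)\,e(n\tau+(\ell,z))
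$$
for which $\phi\,e(m\omega)$ is $\Gamma^J$-invariant in weight~$k$. Let
$J^\circ_{k,m}(L)$ be the subspace where $c(n,\ell;\phi)=0$ for all $n<m$.

The \emph{order} $\ord f$ of a nonzero series $f=(\phi_m)$ is the least $m$
with $\phi_m\ne0$. By~\eqref{eqinv}, this leading coefficient lies in
$J^\circ_{k,m}(L)$. Truncated Cauchy products preserve~\eqref{eqinv}, with
weights added and signs multiplied. For finite~$d$ we put
$p_f(Z)=\sum_{m\le d}\phi_m(\tau,z)e(m\omega)$.

\section{Growth of Jacobi Forms.}\label{secgrowth}

In this section constants may depend on~$L$. For $\phi\in J_{k,m}(L)$ put
$$
\phi^\sharp=|\phi|\,e^{-2\pi mQ(x)v},\qquad \|\phi\|=\max_{v=1/2}\phi^\sharp.
$$
The function $v^{k/2}\phi^\sharp$ is $\Gamma^J$-invariant. We have
$|e(n\tau+(\ell,z))|\,e^{-2\pi mQ(x)v}=e^{-2\pi vE}$, where
\begin{equation}\label{eqE}
E=n+(\ell,x)+mQ(x)\ge\big(\sqrt n-\sqrt{mQ(x)}\,\big)^2 .
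\end{equation}
Hence $e(mQ(x)\tau)\phi(\tau,x\tau+y)$ is bounded for $v\ge1/2$, and the
maximum principle gives $\phi^\sharp\le\|\phi\|$ there. A point with $v<1/2$ is
equivalent to one with imaginary part in $[1/2,1/v]$. Therefore
\begin{equation}\label{eqcoef}
\phi^\sharp\le\max(1,v^{-k})\|\phi\|,\qquad
|c(n,\ell;\phi)|\le\kappa^{-k}e^{2\pi\kappa E}\|\phi\|
\end{equation}
for all $0<\kappa\le1$ and all $x\in L_\R$.

The first lemma is a rigidity statement for positive currents, of the kind
studied in~\cite{SSV}.

\begin{lemma}\label{lemrigid}
Let $u\not\equiv-\infty$ be plurisubharmonic on $\Hone\times L_\C$. If
$U=u-2\pi Q(x)v$ is bounded above and $\Gamma^J$-invariant, then $U$ is
constant.
\end{lemma}

\begin{proof}
For fixed $(x,y)$ the term $Q(x)v$ is harmonic in~$\tau$, so
$e^{aU(\tau,x\tau+y)}$ is subharmonic in $\tau$ for $a=1,2$. Its integral over
$(x,y)\in(L_\R/L)^2$ is bounded, subharmonic and $\SL(2,\Z)$-invariant. Since
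$\SL(2,\Z)\backslash\Hone\cong\C$, this integral is constant. The Laplacians of
the integrands are nonnegative, so they vanish for almost all $(x,y)$. A real
harmonic function with harmonic square is constant. Thus $U$ agrees almost
everywhere with a function of $(x,y)$, which is invariant under $\SL(2,\Z)$.
This group acts ergodically on $(L_\R/L)^2$, because every nontrivial character
has an infinite orbit. So $u=2\pi Q(x)v+\text{constant}$ almost everywhere. Both
sides are plurisubharmonic, so they agree everywhere.
\end{proof}

\begin{lemma}\label{lemsturm}
For each $\delta>0$ there is a $C$ such that, for $k\ge1$, $m\ge Ck$ and
$\phi\in J_{k,m}(L)$,
$$
\|\phi\|\le e^{\delta m}\max_{n\le m/2,\ \ell}|c(n,\ell;\phi)|.
$$
\end{lemma}

\begin{proof}
Otherwise there is a sequence of forms $\phi$ with $m/k\to\infty$,
$\|\phi\|=1$, and $|c(n,\ell;\phi)|\le e^{-\delta m}$ for $n\le m/2$. By
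\eqref{eqcoef}, $\frac1m\log\phi^\sharp\le o(1)$ locally uniformly, and this
function takes the value $0$ in a fixed compact set. By compactness of
plurisubharmonic functions \cite[Theorem~3.2.12]{Ho}, a subsequence of
$\frac1m\log|\phi|$ converges in $L^1_{\rm loc}$ to a plurisubharmonic~$u$. The
function $U=u-2\pi Q(x)v$ is at most~$0$, and it is $\Gamma^J$-invariant
because $k/m\to0$. By Lemma~\ref{lemrigid} it is constant. By Hartogs' lemma
\cite[Theorem~3.2.13]{Ho} the constant is~$0$.

Now estimate the Fourier series on the open set $v>1$, $Q(x)<1/8$. The terms
with $n\le m/2$ contribute $O(m^{r+1}e^{-\delta m})$ to $\phi^\sharp$. For
$n>m/2$ we have $E\ge n/4$ by~\eqref{eqE}. Taking $\kappa=1/2$ in
\eqref{eqcoef}, these terms contribute
$O\big(2^k\sum_{n>m/2}n^re^{-\pi n/4}\big)$. Hence $U\le-\min(\delta,\pi/8)$ on
this set, a contradiction.
\end{proof}

\begin{prop}\label{propgrowth}
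For each $\delta>0$ there is a $C(\delta)$ such that, for $k\ge1$,
$d\le\infty$ and $(\phi_m)\in\FM(k,L,\epsilon)[d]$,
$$
\|\phi_m\|\le e^{\delta m}\max_{n\le\min(d,\,C(\delta)k)}\|\phi_n\|
\qquad(m\le d).
$$
\end{prop}

\begin{proof}
We may assume $\delta\le1$. Apply Lemma~\ref{lemsturm} with $\delta/6$, then
\eqref{eqinv}, and then \eqref{eqcoef} with $x=0$ and $2\pi\kappa=\delta/6$.
When $m/k$ is large in terms of $\delta$, this gives
$$
\|\phi_m\|\le e^{\delta m/6}\max_{n\le m/2,\ \ell}|c(m,\ell;\phi_n)|
\le e^{\delta m/3}\kappa^{-k}\max_{n\le m/2}\|\phi_n\|
\le e^{\delta m/2}\max_{n\le m/2}\|\phi_n\|.
$$
The claim follows by induction on~$m$.
\end{proof}

For $d=\infty$ this already proves convergence on $\Half$, since
$|\phi_m e(m\omega)|=\phi_m^\sharp e^{-2\pi mt}$. For finite~$d$ we use the norm
$|f|=\max_{m\le d}e^{-2\pi m}\|\phi_m\|$.

\begin{prop}\label{propdefect}
For each compact $K\subset\Half$ there are $C,c>0$ such that
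$$
|p_f\circ\sigma-\epsilon p_f|\le e^{Ck-cd}|f|\quad\text{on $K$}
$$
for all $k\ge1$, $d<\infty$ and $f\in\FM(k,L,\epsilon)[d]$.
\end{prop}

\begin{proof}
By \eqref{eqinv} the terms with $n,m\le d$ cancel. It suffices to bound the
terms of $p_f$ with $m\le d<n$ on $K\cup\sigma K$. Choose $\kappa\le1$ with
$v,t\ge2\kappa$ on this set. By \eqref{eqcoef}, and by
Proposition~\ref{propgrowth} with $\delta=2\pi\kappa$, each term is at most
$$
\kappa^{-k}\|\phi_m\|e^{-2\pi\kappa(E+2m)}\le e^{Ck}|f|\,e^{-2\pi\kappa(E+m)}.
$$
Since $E\ge n/2-mQ(x)$ and $x$ is bounded, $E+m$ is at least a fixed positive
multiple of~$n$. There are $O(n^{r+1})$ terms for each $n>d$, and we sum over
these~$n$.
\end{proof}

\section{Almost Invariant Functions.}\label{secalmost}

Fix a neat normal subgroup $\Gamma_1$ of finite index in~$\Gamma$. Limits of
functions are locally uniform. The next result belongs to the theory of
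pseudoconcave spaces~\cite{AG}; we give a direct proof.

\begin{prop}\label{propstable}
Let $F_j\in\OO(\Cone)$ satisfy $F_j\circ\gamma-F_j\to0$ for every
$\gamma\in\Gamma_1$. Then there are $\Gamma_1$-invariant $G_j\in\OO(\Cone)$
with $F_j-G_j\to0$.
\end{prop}

\begin{proof}
By \cite{BB}, the graded ring $R$ of modular forms for $\Gamma_1$ is a finitely
generated normal domain of dimension $r+3$. The manifold
$Y=\Gamma_1\backslash\Cone$ is the complement in $\operatorname{Spec}R$ of the
zero set of the cusp forms, which has codimension $r+1\ge2$. So there is a
homogeneous system of parameters $g_1,\dots,g_{r+3}$ in which $g_1$ and $g_2$
are cusp forms. For $i=1,2$ the set $Y_i=\{g_i\ne0\}$ is a Stein open subset
of~$Y$.

Choose a smooth $\theta$ on $\Cone$ such that
$\sum_{\gamma\in\Gamma_1}\theta\circ\gamma=1$ is a locally finite sum. The
smooth functions $S_j=\sum_\gamma(\theta F_j)\circ\gamma$ live on~$Y$, and
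$S_j-F_j\to0$ with all derivatives. In particular $\bar\partial S_j\to0$. On
$Y_i$ the operator $\bar\partial$ maps the smooth functions onto the closed
$(0,1)$-forms. By the open mapping theorem there are $F^i_j\in\OO(Y_i)$ with
$S_j-F_j^i\to0$. Thus $F^1_j-F^2_j\to0$ on $Y_1\cap Y_2$.

The normal domain $R$ is a finite reflexive module over
$P=\C[g_1,\dots,g_{r+3}]$, so it is the kernel of a matrix $B:P^a\to P^b$.
Holomorphic functions on the preimage in $\operatorname{Spec}R$ of an open set
$W\subset\C^{r+3}$ are thereby identified, as a Fr\'echet space, with the
kernel of $B$ on $\OO(W)^a$. View $F_j^i$ as such a vector on $\{g_i\ne0\}$.

Expand $F_j^1$ as a Laurent series in $g_1$, and let $E_j$ be the part with
nonnegative exponents. It is entire. Where $g_2\ne0$, the remainder $F_j^1-E_j$
is also the principal part of $F_j^1-F_j^2$, so it tends to zero. By the
maximum principle it tends to zero on all of $\{g_1\neq0\}$. Hence $BE_j\to0$
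there, and so on $\C^{r+3}$ by the maximum principle again.

By Cartan's theorems $B$ has closed range on $\OO(\C^{r+3})^a$. So there are
entire vectors $E_j'\to0$ with $BE_j'=BE_j$. Then $G_j=E_j-E_j'$ is a
holomorphic function on $\operatorname{Spec}R$, and $F_j-G_j\to0$ on
$\Cone\cap\{g_1\ne0\}$. The maximum principle extends this to~$\Cone$.
\end{proof}

\section{Vanishing Order and Dimension.}\label{secdim}

In sections~\ref{secdim}--\ref{sechol} we take $L=L_N$ with $N\ge4$, and
\emph{all implied constants are absolute}. Now $J_{w,m}(N)$ is the space
of~\cite{EZ} of weight~$w$ and index $M=Nm$.

Let $m\ge1$ and $0\ne\phi\in J^\circ_{w,m}(N)$. For $|x|\le1/2$ set
$$
\psi(x)=m\max\big(0,1-\sqrt N|x|\big)^2,\qquad\text{so that}\quad
\int_{-1/2}^{1/2}\psi=\frac{2m}{3\sqrt N}.
$$
By \eqref{eqE}, every index in the support of $\phi$ has $E\ge\psi(x)$.

Let $P_a$ be the set of points of exact order $a$ in $(\Q/\Z)^2$, represented
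with $|x|\le1/2$. It is one orbit under $\SL(2,\Z)$, so $\phi$ vanishes to the
same order $\nu_a$ along all curves $z=x\tau+y$ with $(x,y)\in P_a$. Take the
coefficient of $z^{\nu_a}$ in $e(M(x^2\tau+2xz))\phi(\tau,z+x\tau+y)$, and
multiply these coefficients over~$P_a$. The product is a nonzero modular form
for $\SL(2,\Z)$ of weight $(w+\nu_a)|P_a|$ with a unitary multiplier. If it has
a zero of order $\nu$ at a nonelliptic point, the valence formula gives
\begin{equation}\label{eqvalence}
\nu+\sum_{(x,y)\in P_a}\psi(x)\le\frac{(w+\nu_a)|P_a|}{12}.
\end{equation}
For generic $\tau$, the function $\phi(\tau,\cdot)$ has $2M$ zeros modulo
$\Z\tau+\Z$ \cite[Theorem~1.2]{EZ}. Hence
\begin{equation}\label{eqzeros}
\sum_a\nu_a|P_a|\le2M .
\end{equation}

\begin{lemma}\label{lemorder}
If $m>w\sqrt N/8$ then $J^\circ_{w,m}(N)=\{0\}$. Thus every nonzero element of
$\FM(w,N,\epsilon)[d]$ has order at most $w\sqrt N/8$.
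\end{lemma}

\begin{proof}
For $\phi\ne0$ we have $\nu_p=0$ for large primes $p$. Divide
\eqref{eqvalence} by $|P_p|$ and let $p\to\infty$ to get $\int\psi\le w/12$.
\end{proof}

The numerical constant in the next bound is essential.

\begin{prop}\label{propupper}
There is an $N_0$ such that $\dim\FM(w,N,\epsilon)[d]\le w^3N^2/5850$ for all
$N\ge N_0$, $w\ge1$ and $d\le\infty$.
\end{prop}

\begin{proof}
The dimension is at most $\sum_m\dim J^\circ_{w,m}(N)$, and the term $m=0$ is
$O(w)$. Write $m=\theta w\sqrt N$ with $0<\theta\le1/8$. Below, $o(1)$ refers to
$N\to\infty$ and is uniform in $w$ and~$m$.

The number of points of $P_a$ with $x=0$ is Euler's $\varphi(a)$. So
\eqref{eqvalence} gives $\nu_a|P_a|\ge12m\varphi(a)-w|P_a|$. We use
$$
\sum_{a\le X}\varphi(a)=\frac{3X^2}{\pi^2}+O(X\log(2+X)),\qquad
\sum_{a\le X}|P_a|=\frac{X^3}{3\zeta(3)}+O(X^2)
$$
with $X=9m/w$, and obtain
$$
\sum_{a\le X}\nu_a|P_a|\ge B:=\sum_{a\le X}\big(12m\varphi(a)-w|P_a|\big)
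=(b\theta^2+o(1))M,
$$
where $b=2916/\pi^2-243/\zeta(3)$ lies between $93$ and $94$. In particular
$2M-B\asymp M$.

Let $p$ be the least prime with $p^2-1>2M-B$. By the prime number theorem
$p^2=(2-b\theta^2+o(1))M$. Since $X^2=o(M)$, we have $p>X$. So
\eqref{eqzeros} forces $\nu_p=0$ for every nonzero $\phi\in J^\circ_{w,m}(N)$.

If this space has dimension $D\ge1$, choose $\phi\neq0$ such that
$\phi(\tau,1/p)$ vanishes to order at least $D-1$ at a nonelliptic point. The
same then holds for $\phi(\tau,-1/p)$, so \eqref{eqvalence} applies with
$\nu\ge2(D-1)$. We have $\sum_{P_p}\psi=p^2\int\psi+O(pm)$ and $m/p=o(w)$.
Therefore
$$
D\le\frac{Mw}{12}\Big((1-46.5\,\theta^2)(1-8\theta)+o(1)\Big).
$$
The sum over $m$ is at most $(I+o(1))w^3N^2$, where
$$
I=\frac1{12}\int_0^{1/8}\theta(1-46.5\,\theta^2)(1-8\theta)\,d\theta
=\frac1{4608}-\frac{46.5}{983040}<\frac1{5890}.\qedhere
$$
\end{proof}

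To obtain auxiliary forms uniformly in $N$, we restrict them from the
lattice~$E_8$. Let $X_N$ and $X_{E_8}$ be the Baily-Borel compactifications for
$L_N$ and~$E_8$. Fix an even weight $w_1$ and the following forms in
$M_{w_1}(E_8,1)$:
\begin{itemize}
\item forms $\xi_0,\xi_1,\dots$ that embed $X_{E_8}$ in a projective space,
such that $\xi_0$ and $\xi_1$ have no common zero on the one-dimensional
boundary;
\item finitely many cusp forms $\chi_i$ with no common zero in the interior.
\end{itemize}
Choose $\ell\in E_8$ with $Q(\ell)=N$. The map
$(\tau,z,\omega)\mapsto(\tau,z\ell,\omega)$ induces a finite morphism
$X_N\to X_{E_8}$ that sends boundary to boundary. We keep the names $\xi_i$ and
$\chi_i$ for the restrictions. They are sections of an ample line bundle $\LL$
on $X_N$ with $H^0(X_N,\LL^j)=M_{jw_1}(N,1)$.

Put $\Pi(N)=\prod_{p\mid N}(1+p^{-2})$. The covolume of $\Gamma$ is
proportional to $\Pi(N)N^2$, and
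\begin{equation}\label{eqvolume}
\dim M_w(N,1)\sim\Pi(N)N^2w^3/17280\qquad(w\to\infty,\ w_1\mid w);
\end{equation}
see~\cite{GHS}. We make this uniform by the familiar device of
interpolating a Hilbert polynomial.

\begin{lemma}\label{lemlower}
For $N\ge N_0$ and $w=3+jw_1$ with $j\ge1$,
$$
\dim M_w(N,-1)\ge\Pi(N)N^2w^3/17280-O(N^2w^2).
$$
\end{lemma}

\begin{proof}
Let $Y\to X_N$ be a resolution. By Kawamata-Viehweg vanishing,
$P(j)=h^0(Y,K_Y\otimes\LL^j)$ is a cubic polynomial for $j\ge1$. Its leading
coefficient is that of $h^0(\LL^j)$, which is given by~\eqref{eqvolume}. A
section pulls back to $\Half$ outside a set of codimension two, and so defines
a form $F\,d\tau\,dz\,d\omega$ with $F\in M_w(N,-1)$. Thus
$0\le P(j)\le\dim M_w(N,-1)$. Proposition~\ref{propupper} gives $P(j)=O(N^2)$
for $j=1,2,3,4$, so all coefficients of $P$ are $O(N^2)$.
\end{proof}

\section{Meromorphic Forms.}\label{secmero}

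When $N$ has enough small prime factors, the modular forms fill more than half
of the space of finite series. We reach such a level by substituting $jz$
for~$z$.

\begin{prop}\label{propmero}
There is an absolute $C$ with the following property. If $d\ge Ck\sqrt N$ and
$f\in\FM(k,N,\epsilon)[d]$, then there are modular forms $g\ne0$ and $G$ of
level~$N$ and weight $O(k)$ such that $G/g$ has weight $k$ and sign~$\epsilon$,
and $\FJ_d(G)=\FJ_d(g)f$.
\end{prop}

\begin{proof}
Assume $f\ne0$. Since $\prod_p(1+p^{-2})=15/\pi^2>3/2$, we can fix $j$ with
$\Pi(j)>3/2$ and $j^2\ge N_0$. Put $N'=j^2N$. After the substitution of $z/j$
for~$z$, forms of level $N'$ become forms for a subgroup
$\Gamma'\subset\Gamma$, in which the Heisenberg translations are restricted to
$(j\Z)^2$. Comparing covolumes gives $[\Gamma:\Gamma']=O(1)$. In these
coordinates $f$ is also a series of level~$N'$.

There is a form $s\ne0$ of level $N'$ and bounded weight such that $sf$ has
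sign~$1$ and weight $k'$ divisible by~$w_1$. Indeed, there are nonzero Gritsenko
lifts of weights $4$ and~$11$, which have sign~$1$ (see \cite[Lemma~9.3]{AIP}
for weight~$11$), and Lemma~\ref{lemlower} supplies a form of sign $-1$ and
bounded weight.

Let $w=3+Ak'$ for a large absolute integer~$A$. As $\Pi(N')/17280>1/11520$,
Lemma~\ref{lemlower} shows that $M_w(N',-1)$ and $M_{w-k'}(N',-1)$ both have
dimension greater than $w^3N'^2/11700$. They map to $\FM(w,N',-1)[d]$, the
first by truncation and the second by multiplication with~$sf$. By
Lemma~\ref{lemorder} both maps are injective when $d\ge w\sqrt{N'}/8$. By
Proposition~\ref{propupper} their images intersect nontrivially. This gives $g$
and $G$ for~$\Gamma'$.

Multiply $g$ and $G$ by the other conjugates of $g$ under
$\Gamma'\backslash\Gamma$. Then $g$ is a form for~$\Gamma$, and the weights are
still $O(k)$. Since $\Gamma'$ and $z\mapsto z+1$ generate $\Gamma$, it remains
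to show that $D=G(\tau,z+1,\omega)-G(\tau,z,\omega)$ vanishes.

Suppose not, and let $w'$ be the weight of~$D$. Its order $m$ exceeds~$d$,
because $g$ and $f$ are periodic in~$z$. It is an eigenfunction of~$\sigma$, so
its leading coefficient has no terms with $n<m$. It is invariant under a
subgroup of index $I=O(1)$ in~$\Gamma^J$. The product of the $I$ conjugates of
the leading coefficient is therefore a nonzero element of
$J^\circ_{Iw',m}(IN)$. Lemma~\ref{lemorder} gives $m\ll k\sqrt N$, which
contradicts $m>d$ for large~$C$.
\end{proof}

\section{Reduction Theory.}\label{secred}

Let $H(Z)$ be the largest height in the $\Gamma$-orbit of~$Z$, and let $v^*(Z)$
be the largest imaginary part in the $\SL(2,\Z)$-orbit of~$\tau$. Set
$$
T=N^{-1/2}\ \text{ if $N$ is prime},\qquad T=N^{-1}\ \text{ otherwise}.
$$
We use the following consequence of Legendre's sieve.
\begin{itemize}
\item[(S)] Given one residue class modulo each prime dividing $n\ge1$, there is
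an integer $0\le s\ll n^{1/20}$ that lies in none of them.
\end{itemize}

The point $Z$ corresponds to
$\Omega=\left(\begin{smallmatrix}\tau&z\\z&\omega/N\end{smallmatrix}\right)$ in
the Siegel half space. The group $K(N)$ is the automorphism group of the row
lattice $\Lambda=\Z^3\oplus\frac1N\Z$, with $N$ times the standard alternating
form. This form $\langle\ ,\ \rangle$ has type $(1,N)$. For $a,b\in\R^2$ define
$$
|(a,b)|_Z^2=N\,(a\Omega+b)(\IM\Omega)^{-1}\,{}^t\overline{(a\Omega+b)}.
$$
Then $|\lambda|_{\gamma Z}=|\lambda\gamma|_Z$ and
$|\langle\lambda,\lambda'\rangle|\le|\lambda||\lambda'|$, and $\Lambda$ has
covolume~$N$. For primitive $\lambda$, the rank two lattice
$\lambda^\perp/\Z\lambda$, formed with respect to $\langle\ ,\ \rangle$, has
covolume at most~$N$.

Call $\lambda$ \emph{unimodular} if $\langle\lambda,\Lambda\rangle=\Z$; in this
case the covolume equals~$N$. A unimodular vector lies in a hyperbolic summand,
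so these vectors form the $K(N)$-orbit of $\lambda_0=(0,0,0,1/N)$. Direct
computation gives
\begin{equation}\label{eqdict}
|\lambda_0|^2=\frac1t,\qquad
\min(\lambda_0^\perp/\Z\lambda_0)^2=\frac N{v^*},\qquad
\frac{|(0,0,j,a)|^2}{N}=\frac{j^2}v+\frac{N(jx-a)^2}t,
\end{equation}
where $\min$ denotes the length of a shortest nonzero vector.

A \emph{chart} at $Z$ is a pair of coprime integers $(j,a)$ with $j\ge1$ and
$N(jx-a)^2\le1/72$; when $N$ is not prime we require $j=1$. Its \emph{size} is
$v/j^2$. Let $s(Z)\ge0$ be the supremum of the sizes of all charts at points of
$\Gamma^JZ$. On a fixed leaf, $s$ is the supremum of a fixed family of
functions $\IM(\gamma\tau)/j^2$, of which locally only finitely many exceed any
given positive number. In particular $s$ is continuous on each leaf.

\begin{lemma}\label{lemchart}
\begin{enumerate}
\item If $s(Z)\ge72t$ then $H(Z)\ge36t$.
\item There is an absolute $\kappa>0$ such that $s(Z)\ge2\kappa T$ whenever $N$
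is prime or $v^*(Z)\le2$.
\end{enumerate}
In particular $H(Z)\gg T$ for all $Z$ when $N$ is prime.
\end{lemma}

\begin{proof}
(1) We may assume that $Z$ itself has a chart of size at least $72t$. For
$\lambda=(0,0,j,a)$, formula \eqref{eqdict} gives $N/|\lambda|^2\ge36t$. If
$\gcd(j,N)=1$, a block diagonal element of $K(N)$ moves $\lambda$ to
$(0,0,1,0)$, and $N/|(0,0,1,0)|_Z^2$ is the height of $\sigma Z$. Otherwise $N$
is a prime dividing~$j$, and $\lambda/N$ is unimodular. In both cases
$H\ge N/|\lambda|^2$.

(2) Let $N$ be prime. Minkowski's theorem gives a primitive
$(\alpha,\beta,a)\in\Z^3$ with $|\alpha\tau+\beta|^2/v\ll\sqrt N$ and
$N(\beta x-\alpha y-a)^2\le1/72$. Put $j=\gcd(\alpha,\beta)$, and apply a
matrix with bottom row $(\alpha,\beta)/j$. Then $(j,a)$ is a chart of size
$v/|\alpha\tau+\beta|^2\gg T$.

For other $N$, take $\tau$ reduced, so that it lies in a fixed compact set. Let
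$\delta=c/\sqrt N$ with a small absolute $c$, and give $\Z^3$ the norm
$$
\|(\alpha,\beta,a)\|=\max\big(\delta|\alpha|,\ \delta|\beta|,\
|\beta x-\alpha y-a|/\delta\big).
$$
It suffices to find a vector of norm $O(1)$, independently of~$c$, with
$\gcd(\alpha,\beta)=1$. Take a reduced basis $u_i=(\alpha_i,\beta_i,a_i)$. The
product of its norms is $O(\delta)$, and $\|u_1\|\ge\delta$. Hence
$\|u_1\|\ll\delta^{1/3}$, $\|u_2\|\ll1$ and $\|u_1\|\|u_2\|\ll\delta^{2/3}$.

Put $\Delta=\alpha_1\beta_2-\alpha_2\beta_1\ll\delta^{-2}$. If $\Delta=0$, write
$(\alpha_i,\beta_i)=j_i(\alpha_0,\beta_0)$ with integers $j_i$ and
$(\alpha_0,\beta_0)$ primitive. Then $j_1a_2-j_2a_1$ is a nonzero integer of
absolute value at most $2\|u_1\|\|u_2\|$, which is impossible for small~$c$. So
$\Delta\ne0$. As $u_1$ and $u_2$ are independent modulo every prime $p$, the
first two coordinates of $u_2+su_1$ vanish modulo $p$ for at most one class
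of~$s$, and only if $p\mid\Delta$. By (S) they are coprime for some
$s\ll\delta^{-1/10}$, and then $\|u_2+su_1\|\ll1$.

The last assertion follows from (1) and (2) at a point with $t=H$.
\end{proof}

For composite levels we must measure the distance to all the cusps. Let
$\mu(Z)$ be the minimum of $1$ and of the values of $(vt)^{-1/2}$ on the orbit
of $Z$ under the group of~$E_8$. This function is $\Gamma$-invariant, and it is
bounded below on compact subsets of the interior of $X_{E_8}$. Every cusp form
$\chi$ for $E_8$ decreases rapidly:
\begin{equation}\label{eqdecay}
|\chi|_\Pet\ll_{\chi,B}\mu^B\qquad\text{for all }B\ge0.
\end{equation}

If the rows of $(C\ D)$ span an isotropic plane of~$\Lambda$, its squared
covolume is $N|N\det(C\Omega+D)|^2/(vt)$. In terms of the minors $p_{ij}$ of
$(C\ D)$,
$$
N\det(C\Omega+D)=p_{12}(\tau\omega-Nz^2)+Np_{14}\tau-p_{23}\omega-2Np_{13}z+Np_{34}.
$$
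By the Pl\"ucker relation, this is the pairing of $Z$ with a nonzero isotropic
vector of $2U\oplus L_N(-1)$. The primitive isotropic vectors of
$2U\oplus E_8(-1)$ form a single orbit, and one of them has constant
pairing~$1$. It follows that
\begin{equation}\label{eqplane}
\text{every isotropic plane of $\Lambda$ has covolume at least }\mu\sqrt N .
\end{equation}

\begin{lemma}\label{lemcover}
For every $Z$ we have $H\gg\mu^2/N$. The $\Gamma$-orbit of $Z$ contains a point
with $t\ge H/9$ and $\log v^*\le O(\log X)$, where $X=(2+NH)/\mu$.
\end{lemma}

\begin{proof}
We may assume $t=H$, so that $\lambda_0$ is a shortest unimodular vector. Its
length is $l=H^{-1/2}$. Let $b_1,\dots,b_4$ be a reduced basis of $\Lambda$,
with lengths $l_1\le\dots\le l_4$. Since $b_1^\perp/\Z b_1$ has a vector of
length $O(\sqrt N)$, \eqref{eqplane} gives $l_1\gg\mu$. Hence
$l_2\ll(N/\mu)^{1/3}$ and $l_3\ll\sqrt N/\mu$.

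A primitive vector is unimodular if and only if, for each $p\mid N$, it avoids
the radical of $\Lambda/p\Lambda$, which is a plane. So the pairs $(s,s')$
modulo~$p$ for which $b_3+sb_1+s'b_2$ fails at $p$ lie on a line. Apply (S) to
$s'$, to avoid those lines on which $s'$ is constant, and then to~$s$. We get
\begin{equation}\label{eql}
l\ll l_3+N^{1/20}l_2\ll\sqrt N/\mu,
\end{equation}
which is the first claim.

By \eqref{eqdict} and \eqref{eqplane}, $v^*(Z)\le l^2/\mu^2\ll N/\mu^4$. So $Z$
itself proves the second claim unless $N>X^{C_0}$, where $C_0$ is an absolute
constant that we may take as large as we wish. Assume this inequality. Write
$a\approx b$ when $|\log(a/b)|\ll\log X$, with a constant independent of~$C_0$.

Now $l\ge(N/X)^{1/2}\ge N^{0.49}$, whereas $N^{1/20}l_2\ll N^{0.39}$. So
$l\ll l_3$ by \eqref{eql}, and therefore $l_1l_2\ll X$. Thus
$l_1\approx l_2\approx1$ and $l\approx\sqrt N$. By \eqref{eqplane} the integer
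$\Delta=\langle b_1,b_2\rangle$ is nonzero, so $|\Delta|\approx1$.

The lattice $\Lambda_2=\Z b_1+\Z b_2$ contains no unimodular vector, for
otherwise (S) would produce one of the form $b_2+sb_1$ and of length
$O(N^{0.39})$. So $\lambda_0$ has nonzero image in $\Lambda/\Lambda_2$, a
lattice with minimum $\gg l_3\gg l$. This image therefore has length
$\asymp l$, and it is a bounded multiple of a primitive vector.

Let $S=\lfloor l/(|\Delta|l_2)\rfloor\approx\sqrt N$. For $0\le s,s'\le S$ the
vector $\lambda=\lambda_0+\Delta(sb_1+s'b_2)$ has length at most $3l$, and
$$
\alpha:=\langle\lambda,b_1\rangle=\alpha_0-\Delta^2s',\qquad
\beta:=\langle\lambda,b_2\rangle=\beta_0+\Delta^2s .
$$
Choose $s'\in\{0,S\}$ with $|\alpha|\ge S/2$; then $|\alpha|\approx\sqrt N$. By
(S), choose $s\le S$ such that $\beta/\gcd(\beta_0,\Delta^2)$ is prime
to~$\alpha$. Then $\gcd(\alpha,\beta)$ divides $\Delta^2$. Since also
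$\lambda\equiv\lambda_0\bmod\Delta$, the vector $\lambda$ is unimodular.

The primitive vector $u=(\beta b_1-\alpha b_2)/\gcd(\alpha,\beta)$ lies in
$\lambda^\perp$, and $|u|\approx\sqrt N$. Its image $\bar u$ in
$\lambda^\perp/\Z\lambda$ has comparable length, because the distance from
$\lambda$ to $\R\Lambda_2$ is $\gg|\lambda|$. If $\bar u$ is divisible by~$j$,
then $u\equiv n\lambda\bmod j$ with $n$ prime to~$j$. So $j$ divides the image
of $\lambda$ in $\Lambda/\Lambda_2$, and $j=O(1)$.

Thus $\lambda^\perp/\Z\lambda$, which has covolume~$N$, has a primitive vector
of length $\approx\sqrt N$. Its minimum is then $\approx\sqrt N$. Choose
$\gamma\in K(N)$ with $\lambda_0\gamma=\lambda$. By \eqref{eqdict}, the point
$\gamma Z$ is as required.
\end{proof}

\section{Holomorphicity.}\label{sechol}

We first prove a Sturm bound that holds uniformly on all surfaces in~$X_N$.

\begin{prop}\label{propsurface}
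There is an absolute $C$ with the following property. Let $\bar V\subset X_N$
be an irreducible closed surface, with preimage $V\subset\Half$. Let
$G\in M_w(N,1)$ with $w=jw_1>0$, and let $D\ge Cw/T$. If $|G|e^{2\pi Dt}$ is
bounded on $V\cap\{t\ge1,\ v\ge1/2\}$, then $G$ vanishes on~$V$.
\end{prop}

\begin{proof}
Suppose that $G$ does not vanish on~$V$.

\emph{Step 1: a point where $G$ is large.} For a section $F$ of $\LL^a$ put
$\|F\|=|F|/\max_i|\xi_i|^a$. Fix $\delta>0$ such that
$K=\{\|\xi_0\|\le\delta,\ \|\xi_1\|\le\delta\}$ misses the boundary of
$X_{E_8}$. Denote its preimage in $X_N$ by $K$ as well. We claim that
$$
\max_{\bar V}\|G\|\le\delta^{-j}\max_{\bar V\cap K}\|G\|.
$$
Let $P\in\bar V\setminus K$, say with $\xi_0=c\,\xi_1$ at $P$ and $|c|\le1$.
This equation holds on a complete curve in $\bar V$ through~$P$. The part of
the curve where $\|\xi_1\|>\delta$ is relatively compact in an affine curve,
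and its boundary lies in~$K$. The maximum principle for $G/\xi_1^j$ on this
part proves the claim.

Scale $G$ so that its maximum on $\bar V\cap K$ is $1$, attained at
$Z_0\in V$. Then $\mu(Z_0)\gg1$, and $|\chi|_\Pet(Z_0)\gg1$ for one of the
forms $\chi=\chi_i$. Define the $\Gamma$-invariant function
$$
u=\frac1{2w}\log|G\chi^j|_\Pet=\frac1{2w}\log|G\chi^j|+\frac12\log(vt).
$$
We have $|G\chi^j|_\Pet=\|G\|\max_i|\xi_i\chi|_\Pet^j$. So \eqref{eqdecay}
gives, for every $B\ge0$,
\begin{equation}\label{equ}
u(Z_0)\ge-O(1),\qquad u\le O_B(1)-B\log(1/\mu)\quad\text{on }V.
\end{equation}
Moreover $u+\pi Dt/w$ is bounded above on~$V$. For $t\le1$ this follows from
\eqref{equ}. For $t\ge1$ we may assume $v\ge1/2$, and it follows from the
hypothesis, \eqref{eqdecay} and $vt\le\mu^{-2}$.

\emph{Step 2: a barrier.} If $N$ is prime put $h=0$. Otherwise let $h(\tau)$ be
a fixed smooth $\SL(2,\Z)$-invariant function that equals $-\frac12\log v^*$
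for $v^*\ge2$. Put
$$
\varsigma=\max\Big(1,\frac{s(Z)}{\kappa T}\Big),\qquad
\rho=\frac{At}T-\frac12\log\frac tT+h+B_0(\varsigma-\log\varsigma),
$$
where $B_0$, and afterwards $A$, are large absolute constants. Implied
constants below do not depend on~$A$.

We claim that $u+\rho$ is plurisubharmonic on every leaf. Let $\nabla^2$ be the
hyperbolic Laplacian in~$\tau$, so that $\nabla^2\log v=-1$. On a leaf,
$\varsigma-\log\varsigma$ is locally the maximum of the constant $1$ and of
finitely many functions $a-\log a$, each used where $a\ge1$, with $a$ a multiple
of some $\IM(\gamma\tau)$. So it is subharmonic, and its Laplacian is at least
$1$ on the open set $\varsigma>1$. By Lemma~\ref{lemchart}(2), this set is the
whole leaf for prime~$N$, and it always contains $\{v^*\le2\}$. For composite
$N$ we have $\nabla^2h=1/2$ where $v^*>2$, and $\nabla^2h$ is bounded. Hence
$\frac12\log v+h+B_0(\varsigma-\log\varsigma)$ is subharmonic for large~$B_0$.
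The rest of $u+\rho$ is $\frac1{2w}\log|G\chi^j|+At/T$ plus a constant. This
proves the claim.

By Lemmas~\ref{lemchart} and~\ref{lemcover}, there is an absolute $\eta>0$ with
$H(Z_0)\ge24\eta T$. Define
$$
\DD=\{Z\in V:\ t\ge\eta T,\ s(Z)\le72t\},\qquad \mathcal M=\sup_\DD\,(u+\rho).
$$
On $\DD$ we have $\rho\le(A+O(1))t/T$. So $\mathcal M<\infty$ if $C$ is large
in terms of~$A$.

Let $Z\in V$ have $H\ge9\eta T$. Let $Z'$ be a point of its orbit with $t=H$ if
$N$ is prime, and the point given by Lemma~\ref{lemcover} otherwise. By
Lemma~\ref{lemchart}(1), $Z'\in\DD$. For an absolute $C_1$ we have
$\rho(Z')\ge AH/(9T)-C_1\log((2+H/T)/\mu)$. So, for large~$A$,
\begin{equation}\label{eqbest}
\rho(Z')\ge\frac{AH}{12T}+1-C_1\log(1/\mu).
\end{equation}
Taking $Z=Z_0$ gives
\begin{equation}\label{eqlowerM}
\mathcal M\ge2A\eta-O(1).
\end{equation}

\emph{Step 3: the maximum principle.} The hypersurface $V$ meets each leaf in
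an analytic set without isolated points. On its intersection with $\DD$, the
function $u+\rho$ is plurisubharmonic and bounded above. Add
$-\delta'\log|(\tau+i)(\omega-Q(x)\tau+i)|$, which tends to $-\infty$ at
infinity, apply the maximum principle, and let $\delta'\to0$. This shows that
$\mathcal M$ is the supremum of $u+\rho$ over the points $Z\in\DD$ with
$t=\eta T$ or $s(Z)=72t$.

If $t=\eta T$, then $u+\rho\le A\eta+O(1)$ by~\eqref{equ}. If $s(Z)=72t$, then
$H\ge36t$, so that $\rho(Z)\le AH/(18T)$ for large~$A$. There are two cases.
\begin{itemize}
\item If $C_1\log(1/\mu)\le AH/(36T)$, then \eqref{eqbest} gives
$\rho(Z')\ge\rho(Z)+1$. Since $u(Z')=u(Z)$, we get
$(u+\rho)(Z)\le\mathcal M-1$.
\item Otherwise $\rho(Z)\le2C_1\log(1/\mu)$, and \eqref{equ} with $B=2C_1$
gives $(u+\rho)(Z)\le O(1)$.
\end{itemize}
Therefore $\mathcal M\le A\eta+O(1)$. For large $A$ this contradicts
\eqref{eqlowerM}.
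\end{proof}

\begin{theorem}\label{thholo}
There is an absolute $C$ with the following property. Let $g\ne0$ and $G$ be
modular forms of level~$N$ and weights $w-k$ and~$w$, where $k\ge1$. Suppose
that $\FJ_d(G)=\FJ_d(g)f$ for some $f\in\prod_{m\le d}J_{k,m}(N)$, where
$Cw/T\le d<\infty$. Then $F=G/g$ is holomorphic.
\end{theorem}

\begin{proof}
Suppose that $F$ has a pole. Choose a component $V$ of the divisor of~$g$,
taken together with its $\Gamma$-translates, that maximizes the ratio of the
pole order of $F$ to the vanishing order of~$g$. Write this ratio as $a/b$,
where $0<a\le b$ are multiples of~$w_1$. Then $G_1=g^aF^b$ is a holomorphic
form of sign~$1$ that does not vanish on~$V$. Its weight is a multiple of
$w_1$ and at most~$bw$. For $0\le i<b$ the forms $g^aF^i$ are holomorphic and
vanish on~$V$. Hence
$$
\Theta=g^a(F-p_f)^b=\sum_{i=0}^b\binom bi g^aF^i(-p_f)^{b-i}
$$
is holomorphic on $\Half$, is bounded on $\{t\ge1,\ v\ge1/2\}$, and equals
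$G_1$ on~$V$.

From $g^{b-a}\Theta=(G-gp_f)^b$ and Lemma~\ref{lemorder}, the order of $\Theta$
is at least $D=b(d-w\sqrt N/8)$. By the Schwarz lemma in the variable
$e(\omega)$, the function $|\Theta|e^{2\pi Dt}$ is bounded on
$\{t\ge1,\ v\ge1/2\}$. For large $C$, Proposition~\ref{propsurface} shows that
$G_1$ vanishes on~$V$, a contradiction.
\end{proof}

\section{Main Theorems.}

\begin{proof}[Proof of Theorem~\ref{thmain}]
By Proposition~\ref{propgrowth}, a series of any length is determined by its
coefficients of index at most $C(1)k$. This proves injectivity. It also reduces
surjectivity for $d=\infty$ to surjectivity for large finite~$d$.

If no $C_L$ exists, there are a sign $\epsilon$ and finite $k_j,d_j$ with
$d_j/k_j\to\infty$ such that $\FJ_{d_j}$ is not surjective in weight~$k_j$. The
target is finite dimensional, so it contains an $f_j$ with
\begin{equation}\label{eqriesz}
|f_j|=1,\qquad|f_j-\FJ_{d_j}(G)|\ge1\quad\text{for all }G\in M_{k_j}(L,\epsilon).
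\end{equation}
Put $F_j=\zeta^{-k_j}p_{f_j}\in\OO(\Cone)$, and let $\chi$ be the character of
$\Gamma$ that belongs to~$\epsilon$. Each $F_j$ is $\Gamma^J$-invariant, and
$F_j\circ\sigma-\epsilon F_j\to0$ by Proposition~\ref{propdefect}. Since
$\Gamma^J$ and $\sigma$ generate $\Gamma$, we have
$F_j\circ\gamma-\chi(\gamma)F_j\to0$ for every $\gamma\in\Gamma$.

Proposition~\ref{propstable} gives $\Gamma_1$-invariant $G_j$ with
$F_j-G_j\to0$. Average $G_j$ over $\Gamma/\Gamma_1$ against~$\chi$, and then
take its component of degree $-k_j$ by averaging over the unit circle in
$\C^\times$. Both operations preserve $F_j-G_j\to0$. We may therefore regard
$G_j$ as an element of $M_{k_j}(L,\epsilon)$, with $p_{f_j}-G_j\to0$
on~$\Half$.

The set $\{v=1/2,\ t=1\}$ is compact modulo the Heisenberg group and
$\tau\mapsto\tau+1$. Cauchy's inequality in $e(\omega)$ now gives
$$
|f_j-\FJ_{d_j}(G_j)|\le\sup_{v=1/2,\ t=1}|p_{f_j}-G_j|\longrightarrow0,
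$$
which contradicts \eqref{eqriesz}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thpara}]
By Theorem~\ref{thmain} we may assume $N\ge4$ and $d<\infty$. Let $d\ge Ck/T$
with $C$ large. Injectivity follows from Lemma~\ref{lemorder}. Given
$f\in\FM(k,N,\epsilon)[d]$, take $g$ and $G$ from Proposition~\ref{propmero}.
By Theorem~\ref{thholo}, $F=G/g$ lies in $M_k(N,\epsilon)$. If the difference
$f-\FJ_d(F)$ were nonzero, its order would exceed $d-\ord g\ge k\sqrt N/8$.
Lemma~\ref{lemorder} excludes this.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thsharp}]
(1) For large $k\equiv3\bmod w_1$, Lemma~\ref{lemlower} gives
$\dim M_k(N,-1)\gg k^3N^2$. The dimension formulae of \cite{EZ} give
$\sum_{m\le d}\dim J_{k,m}(N)\ll kN(d+1)^2$. The claim follows.

(2) We identify an index with the polynomial $n+bX+NmX^2$. There is a weakly
holomorphic Jacobi form $\phi$ of weight~$4$ and index~$N$ with $c(0,0)=0$,
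whose only nonzero coefficients with $b^2>4Nn$ are
$$
c(n,b)=1\qquad\text{for }b^2-4Nn=1,\quad b\equiv\pm(N+1)\bmod2N .
$$
Indeed, the obstructions to prescribing a principal part are holomorphic
modular forms of weight $-3/2$ \cite[Theorem~3.1]{Bo}, and there are none. Such
pairs $(n,b)$ exist because $N\equiv2\bmod4$, and they have $n\ge1$. The formal
Gritsenko lift $\mathfrak f=\sum_{m\ge1}(\phi|V_m)e(m\omega)$ has coefficients
$\sum_{a\mid(n,b,m)}a^3c(nm/a^2,b/a)$. So it satisfies \eqref{eqinv} with
$\epsilon=1$. Let $j\ge1$ and $k=4+jw_1$.

We claim that the coefficients of $\chi_i^j\mathfrak f$ of index $m<jN/2$ are
holomorphic Jacobi forms. An index of $\mathfrak f$ that takes a negative value
is a positive integral multiple of
$$
\lambda=(c_1X-a_1)(c_2X-a_2),\qquad c_1,c_2>0,\quad N\mid c_1c_2,\quad
a_2c_1-a_1c_2=\pm1 .
$$
After renumbering the factors, the congruence for $b$ says that
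$a_1c_2\equiv N/2\bmod N$. So $c_1$ is prime to $N/2$, and $c_2$ is odd. It
follows that $N/2$ divides $c_2$ and that $c_1$ is even.

Every index therefore takes a value in $(2/c_1^2)\Z$ at $a_1/c_1$. Each index
of $\chi_i^j$ is a sum of $j$ positive definite indices. Suppose that an index
$\nu$ of $\chi_i^j\mathfrak f$, with leading coefficient~$Nm$, takes a negative
value. Then both of its roots lie between the roots of some $\lambda$ as above,
and these are $1/(c_1c_2)$ apart. Hence
$$
\frac{2j}{c_1^2}\le\nu(a_1/c_1)\le\frac{Nm}{(c_1c_2)^2},
$$
so $m\ge2jc_2^2/N\ge jN/2$. This proves the claim.

Let $k\sqrt N/5\le d<jN/2$. By the claim, the truncation of
$\chi_i^j\mathfrak f$ lies in $\FM(k,N,1)[d]$. Suppose that it equals
$\FJ_d(G_i)$, and that $\chi_i^j\mathfrak f-G_i$ is nonzero, of order $m>d$.
Every index of its leading coefficient has $n\ge m$ and is bounded below on
$\R$ by $-m/(4N)$. So the proof of Lemma~\ref{lemorder} applies with
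$\psi-m/(4N)$ in place of~$\psi$. It gives $m\le k\sqrt N/5$, a contradiction.
Thus $\chi_i^j\mathfrak f=G_i$.

If $\FJ_d$ were surjective, this would hold for all~$i$. The $\chi_i$ have no
common zero, so the quotients $G_i/\chi_i^j$ would define a holomorphic modular
form with expansion~$\mathfrak f$. That is impossible, because $\phi$ is not a
holomorphic Jacobi form. Finally, for small $c$ and large~$N$, the integer
$d=\lfloor ckN\rfloor$ lies in the range above for every~$j$.
\end{proof}

\section{Concluding Remarks.}

Proposition~\ref{propmero} and Theorem~\ref{thsharp} account for the two scales
in Theorem~\ref{thpara}. At every level, $O(k\sqrt N)$ coefficients already tie
a solution of the involution condition to a meromorphic paramodular form. The
further coefficients serve only to detect poles. For $N\equiv2\bmod4$, the
singular terms that belong to a suitable Humbert surface of discriminant one
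can stay hidden until an index of order~$kN$.

We have not computed the constants, and the proof of Theorem~\ref{thmain}
obtains $C_L$ by compactness. The growth of $C_L$ with $L$ in higher rank
remains open, as does the exact order of the required length at each individual
composite level.

\end{document}
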